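\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}

\title{Euclidean algorithms and an exact local-global theorem for thin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Rosen continued fractions of index five terminate exactly on
$\Q(\sqrt5)$. Thus a thin group can have an orbit as large as that of
an arithmetic group. We show that this also happens in simple groups of
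higher rank. For every integral quadratic form of signature $(p,q)$ with
$p\ge4$ and $q\ge3$, we construct a finitely generated thin group with an
orbit on the primitive zeros that is defined by congruence conditions
alone. In signature $(p,2)$, $p\ge3$, we obtain thin groups with finitely
many orbits on all rational isotropic lines. The proofs use a Euclidean
algorithm whose steps are supplied by the spectral gap of congruence
hyperbolic manifolds.
\end{abstract}

\maketitle

\section{Introduction}
Rosen \cite{R} devised his continued fractions in order to understand the
Hecke groups $G_k$, generated by $z\mapsto-1/z$ and
$z\mapsto z+2\cos(\pi/k)$. An expansion is finite precisely on the orbit
$G_k(\infty)$. The metric theory of approximation by this orbit is well
developed: Kraaikamp, Nakada and Schmidt \cite{KNS} obtain its Hurwitz
constant from the Legendre constant of a mediant map. A more basic
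question is arithmetic. Which numbers belong to the orbit? For the first
non-arithmetic Hecke group there is a complete answer.

\begin{Thm}[Leutbecher \cite{Le}]\label{leut}
One has $G_5(\infty)=\Q(\sqrt5)\cup\{\infty\}$.
\end{Thm}

A subgroup of an arithmetic group is called \emph{thin} if it is Zariski
dense and of infinite index, see \cite{Sa}. The group $G_5$ is thin in the
Hilbert modular group of $\Q(\sqrt5)$, regarded as an arithmetic group
over $\Q$. The latter is, up to isogeny and commensurability, the
orthogonal group of a rational form of signature $(2,2)$, whose rational
isotropic lines are the points of $\Q(\sqrt5)\cup\{\infty\}$. So
Theorem~\ref{leut} says that a thin group reaches every rational point of
a quadric. McMullen \cite{Mc} extended it to all Veech lattices with
quadratic trace field. For Hecke groups with trace field of larger degree
the corresponding statement fails \cite{AS}, and no description of
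$G_k(\infty)$ is known, see \cite{W}. We do not settle that problem.

We ask instead whether the phenomenon is peculiar to products of two
copies of $\SL_2(\R)$. The orbits usually met in the theory of thin groups
are very sparse in the varieties containing them, and local-global theorems
concern almost all values of a linear form on such an orbit, see \cite{K}.
In real rank one, large orbits can be obtained from normal subgroups, such
as the fiber group of the figure-eight knot. In higher rank the normal
subgroup theorem of Margulis removes this source of examples.

Our main result is that thin groups with arithmetically defined orbits
exist there all the same.

\begin{Thm}\label{exact}
Let $Q$ be an integral quadratic form on $\Z^n$ of signature $(p,q)$, where
$n=p+q$, $p\ge4$ and $q\ge3$. Let $w^0\in\Z^n$ be primitive, with
$m=Q(w^0)\ge0$. Then there are a finitely generated thin subgroup $\Gamma$
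of $\SO(Q,\Z)$ and an integer $M\ge1$ such that
\[
\Gamma w^0=\{\,w\in\Z^n \text{ primitive}\,:\, Q(w)=m,\
w\equiv\gamma w^0 \bmod M\text{ for some }\gamma\in\Gamma\,\}.
\]
\end{Thm}

Thus the local-global principle holds for the orbit itself, without
exceptions. Equivalently, $\Gamma w^0$ is the orbit of a congruence
subgroup of $\SO(Q,\Z)$. If $p,q\ge4$, then replacing $Q$ by $-Q$ shows that
any primitive vector can serve as $w^0$.

In signature $(p,2)$ we extend Theorem~\ref{leut} to all rational points at
once. These are the zero-dimensional cusps of orthogonal modular varieties.

\begin{Thm}\label{cusps}
Let $Q$ be an integral quadratic form of signature $(p,2)$, with $p\ge3$.
Then $\SO(Q,\Z)$ has a finitely generated thin subgroup with only finitely
many orbits on the rational isotropic lines of $Q$.
\end{Thm}

The split form with $p=3$ gives a finitely generated thin subgroup of
$\Sp_4(\Z)$ with finitely many orbits on rational Lagrangian planes.
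Theorems \ref{exact} and \ref{cusps} together treat the zeros of all forms
of real rank at least two in $n\ge5$ variables, apart from signature
$(3,3)$. The method also applies to primitive vectors under $\SL_n(\Z)$.

\begin{Thm}\label{linear}
Let $n\ge4$ and $\varepsilon>0$. There are a finitely generated thin
subgroup $\Gamma$ of $\SL_n(\Z)$ and a $\Gamma$-invariant convex cone
$\Omega\subset\R^n$, of angular diameter less than $\varepsilon$, such that
the primitive vectors outside $\Omega\cup-\Omega$ form finitely many
$\Gamma$-orbits.
\end{Thm}

Our groups are of a familiar kind. They come from bending a hyperbolic
manifold along totally geodesic walls, as in Johnson and Millson \cite{JM},
Mess \cite{Me}, and Beyrer and Kassel \cite{BK}. Ballas and Long \cite{BL}
use bending, and Audibert, Douba, Lee and Marquis \cite{ADLM} use
reflections, to construct thin groups. What is new here is the
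determination of orbits.

A vector determines a hyperbolic hyperplane. We move the hyperplane until
it meets a wall at a prescribed angle, and then reflect in the bent wall.
These two steps correspond to the translation and the inversion of a
continued fraction map. The difficulty is that only the stabilizer of one
chamber, a group of infinite covolume, is available for the first step.
Proposition~\ref{connected} shows that on rational hyperplanes meeting the
chamber this group is as good as a lattice. Douba and Vargas Pallete
\cite{DV} prove that certain hypersurfaces with wide collars do not separate
closed congruence manifolds. Our proposition is a statement of this type for
all rational hyperplanes simultaneously. It is also an arithmetic
counterpart of the rigidity of planes found by McMullen, Mohammadi and Oh
\cite{MMO}.

\subsection{Outline}
Section~\ref{sec:walls} treats walls and chambers. In
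Section~\ref{sec:bent} we define the bent groups and show that they are
thin. Theorems \ref{cusps}, \ref{exact} and \ref{linear} are proved in
Sections \ref{sec:cusps}, \ref{sec:exact} and \ref{sec:linear},
respectively. We use standard facts on quadratic forms \cite{Ca} and on
arithmetic groups \cite{Bo} freely.

\section{Walls and Chambers}\label{sec:walls}
We write $Q(v)=\ip vv$, and denote by $\tau_v$ the reflection
$w\mapsto w-2\ip wv v/Q(v)$.

Throughout, $X$ is a rational quadratic space of signature $(p,1)$, with
$p\ge3$, and $L_X$ is the lattice spanned by an orthogonal basis on which
$Q$ takes integer values. One basis vector $e$ is distinguished, with
$a=Q(e)>0$. Thus $\ip{L_X}e=a\Z$. \emph{If $p=3$, we assume that $e^\perp$
is anisotropic over $\Q$.}

Let $\HH$ be one sheet of $\{Q=-1\}$ in $X\otimes\R$. The subgroup
$\Delta_0$ of $\SO(L_X)$ preserving $\HH$ is a lattice. For $Q(x)>0$, put
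$P_x=x^\perp\cap\HH$. Recall that $P_x$ and $P_{x'}$ cross if and only if
$\ip x{x'}^2<Q(x)Q(x')$. If one of the half-spaces $\{\ip x\cdot\ge0\}$,
$\{\ip{x'}\cdot\ge0\}$ contains the other, then
$\ip x{x'}\ge\sqrt{Q(x)Q(x')}$. If they are disjoint, then
$\ip x{x'}\le-\sqrt{Q(x)Q(x')}$.

\subsection{The walls}
Put $R=2^{p+3}$. Let $e_1=e,e_2,\dots,e_r$ be elements of $\Delta_0e$ with
\begin{equation}\label{spacing}
|\ip{e_i}{e_j}|>a\cosh 2R\qquad(i\ne j).
\end{equation}
Let $N$ be a multiple of $8\det L_X$, sufficiently large in terms of $L_X$
and the $e_j$. Let $\Delta$ be any congruence subgroup of $\SO(L_X)$ whose
elements are $\equiv1\bmod N$.

The group $\Delta$ is torsion-free. Each of its elements is a square in
$\SO(X\otimes\Q_\ell)$ for primes $\ell\mid N$, and has unit spinor norm at
all other primes. Since $-1$ is not a $2$-adic square, its spinor norm is
trivial. In particular $\Delta\subset\Delta_0$.

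\begin{Def}
The \emph{walls of type $j$} are the hyperplanes $P_{\delta e_j}$, with
$\delta\in\Delta$. A \emph{chamber} is the closure of a component of the
complement of the walls.
\end{Def}

We have $\ip{\delta e_i}{\delta'e_j}\equiv\ip{e_i}{e_j}\bmod N$. For large
$N$ this gives, as in \cite{Mi},
\[
|\ip{\delta e_i}{\delta'e_j}|\ge|\ip{e_i}{e_j}| .
\]
So distinct walls are disjoint, and walls of different types are more than
$2R$ apart. The walls are locally finite, since their normals are lattice
vectors of fixed norm. Chambers and walls are therefore the vertices and
edges of a tree.

Let $C$ be the chamber adjacent to $P_e$ on which $\ip e\cdot\le0$, and let
$\Gamma_C$ be its stabilizer in $\Delta$. Each wall of $C$ has an
\emph{outward normal} $\nu\in\pm\Delta e_j$, with $\ip\nu\cdot\le0$ on $C$.
The complement of $C$ is the disjoint union of the half-spaces
$\{\ip\nu\cdot>0\}$. An element of $\Delta$ taking one outward normal to
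another preserves $C$. Hence the outward normals form finitely many
$\Gamma_C$-orbits, and $\Gamma_C$ contains their stabilizers $\Delta_\nu$.

The group $\Delta$ acts on the tree without inversions and with finite
quotient. Both $\Delta$ and the edge stabilizers are arithmetic, hence
finitely generated. By a standard fact of Bass--Serre theory, the vertex
stabilizer $\Gamma_C$ is then finitely generated.

\subsection{The walls disconnect no rational hypersurface}
We need the following uniform spectral gap. It is due to Selberg \cite{Se}
and Jacquet and Langlands \cite{JL} in dimension two, and to Burger and
Sarnak \cite{BS}, with a better constant, in higher dimensions.

\begin{Thm}\label{gap}
Let $\Sigma$ be the quotient of a hyperbolic space of dimension at least two
by a torsion-free congruence subgroup of the special orthogonal group of a
rational form. Then $\int|\nabla f|^2\ge\frac3{16}\int f^2$ for every bounded
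Lipschitz function $f$ on $\Sigma$ of mean zero.
\end{Thm}

\begin{Lem}\label{good}
There is a $\Delta_0$-invariant closed set $\mathcal G\subset\HH$ with the
following properties.
\begin{itemize}
\item[(i)] A point of $\mathcal G$ lying on a wall is at distance more than
$2R$ from all other walls.
\item[(ii)] If $x\in X$ and $P_x$ crosses a wall $P_\nu$ along $J$, then
$(\Delta_x\cap\Delta_\nu)\backslash J$ has finite volume, and at least half
of this volume comes from $\mathcal G$.
\end{itemize}
\end{Lem}

\begin{proof}
If $p=3$, take $\mathcal G=\Delta_0P_e$. As $e^\perp$ is anisotropic,
$\mathcal G$ is compact modulo $\Delta_0$, and $J$ projects to a closed
geodesic. This gives (ii).

If $p\ge4$, choose a $\Delta_0$-invariant family of disjoint open horoballs
$\mathcal B$, one at each cusp. Let $\mathcal B'\subset\mathcal B$ be the
horoball at depth $1$, and let $\mathcal G$ be the complement of all the
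$\mathcal B'$. Again $\mathcal G$ is compact modulo $\Delta_0$. The rational
subspace $J$ has dimension $p-2\ge2$, so its quotient has finite volume. If
$J\cap\mathcal B'$ is non-empty, it is a ball or a horoball of $J$, and its
$1$-neighborhood in $J$ lies in $\mathcal B$. Modulo the stabilizer of
$\mathcal B$, this neighborhood has at least $\exp(p-3)>2$ times the volume
of $J\cap\mathcal B'$. Summing over the horoballs gives (ii).

In both cases $\mathcal G=\Delta_0\mathcal K$, with $\mathcal K$ compact and
independent of $N$. Only finitely many $v\in L_X$ with $Q(v)=a$ have $P_v$
within $2R$ of $\mathcal K$. For large $N$ they are pairwise incongruent
modulo $N$. Two walls of the same type have congruent normals, and this
remains true after applying an element of $\Delta_0$. So (i) holds for walls
of the same type. For walls of different types it follows from
\eqref{spacing}.
\end{proof}

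\begin{Prop}\label{connected}
Let $x\in X$, with $Q(x)>0$ and $P_x$ not a wall. Then $\Delta_x$ acts
transitively on the chambers which meet $P_x$.
\end{Prop}

\begin{proof}
Since $P_x$ crosses every wall that it meets, it meets the interior of every
chamber that it meets. Cut $\Sigma=\Delta_x\backslash P_x$ along the images
of the walls. The resulting pieces correspond to the orbits in question.

Let $E$ be a piece, with universal cover $\tilde E\subset P_x$. From each
point of $\partial\tilde E\cap\mathcal G$, draw the inward normal segment of
length $R$ in $P_x$. By Lemma~\ref{good}(i), these segments stay in
$\tilde E$ and are pairwise disjoint. At distance $t$ from the boundary, the
normal coordinates have Jacobian $\cosh^{p-2}t\ge1$. So Lemma~\ref{good}(ii)
gives
\[
\vol E\ge\tfrac12R\,\area\partial E .
\]
The points of $E$ within distance $1$ of $\partial E$ therefore have volume
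at most
\[
2^{p-2}\area\partial E\le\tfrac1{16}\vol E .
\]
Let $f_E$ equal $\min(1,\operatorname{dist}(\cdot,\partial E))$ on $E$, and
zero elsewhere. Then
$\int|\nabla f_E|^2\le\frac1{15}\int f_E^2$.
If there were two pieces, a non-zero linear combination of their functions
would have mean zero and would satisfy the same inequality. But $\Delta_x$
is a congruence subgroup of $\SO(x^\perp)$, so this contradicts
Theorem~\ref{gap}.
\end{proof}

\subsection{Orbits of the chamber group}
\begin{Cor}\label{same}
Let $x\in X$, with $Q(x)>0$ and $P_x$ not a wall, and let $x'\in\Delta x$.
If both $P_x$ and $P_{x'}$ meet $C$, then $x'\in\Gamma_Cx$.
\end{Cor}

\begin{proof}
Write $x'=\delta x$. Then $P_x$ meets $C$ and $\delta^{-1}C$, so
$\delta^{-1}C=\eta C$ for some $\eta\in\Delta_x$. Now
$\delta\eta\in\Gamma_C$ takes $x$ to $x'$.
\end{proof}

Any wall is crossed by some rational hyperplane, so adjacent chambers are
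$\Delta$-equivalent. Thus $\Delta$ is transitive on chambers. Consequently
\emph{$C$ has walls of every type, and has at least two walls.}

For $Q(x)>0$, put $\theta(x)=\ip xe/\sqrt{aQ(x)}$. When $|\theta(x)|<1$, this
is the cosine of the angle between $P_x$ and $P_e$.

\begin{Cor}\label{angle}
For each non-empty open interval $I\subset(-1,1)$ there is a finite set
$F_I\subset X$ with the following property. If $x\in X$, $Q(x)>0$ and $P_x$
meets $C$, then $\Gamma_Cx$ contains either a vector with $\theta\in I$, or
a multiple of an element of $F_I$.
\end{Cor}

\begin{proof}
Distinct $\Delta$-orbits of primitive $x\in L_X$ with $Q(x)>0$ give distinct
closed orbits of $\SO(p-1,1)^\circ$ in $\Delta\backslash\SO(p,1)^\circ$. By
the theorem of Mozes and Shah \cite{MS}, any infinite sequence of distinct
such orbits becomes equidistributed, since $p\ge3$. Hence all but finitely
many of these $\Delta$-orbits contain a vector with $\theta\in I$. Its
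hyperplane crosses $P_e$, so it meets $C$ and is not a wall, and
Corollary~\ref{same} applies. In each of the remaining $\Delta$-orbits, the
vectors whose hyperplanes meet $C$ form finitely many $\Gamma_C$-orbits. For
walls this was noted above, and otherwise it is Corollary~\ref{same}.
\end{proof}

\section{The Bent Groups}\label{sec:bent}
\subsection{Definition}
Let $V=X\perp Y$, where $Y$ has an orthogonal basis $u_1,\dots,u_r$ with
$Q(u_j)=-d_j$. We assume that each $d_j$ is a positive integer and that
$ad_j$ is not a square. Thus $V$ has signature $(p,q)$, with $q=r+1$. Put
$L=L_X\oplus\bigoplus\Z u_j$, and let $\Delta$ act trivially on $Y$. Vectors
of $V$ are written $w=x+y$, with $x\in X$ and $y=\sum y_ju_j$.

Choose positive integers $A_j,B_j$ with $A_j^2-ad_jB_j^2=1$, and put
\[
\kappa_j=2A_j^2-1=1+2ad_jB_j^2 .
\]

\begin{Def}
To an outward normal $\nu$ of $C$, of type $j$, we attach the \emph{root}
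\[
\hat\nu=A_j\nu+aB_ju_j .
\]
The group $\hat\Gamma$ is generated by $\Gamma_C$ and the reflections
$\tau_{\hat\nu}$.
\end{Def}

One has $Q(\hat\nu)=a$. Put $s=\ip x\nu/a$ and
$t=\ip w{\hat\nu}/a=A_js-d_jB_jy_j$. Then $\tau_{\hat\nu}$ changes only $x$
and $y_j$, by the rule
\begin{equation}\label{refl}
x'=x-2A_jt\,\nu,\qquad y_j'=\kappa_jy_j-2aA_jB_js .
\end{equation}
So $\hat\Gamma$ preserves $L$. Since $\Gamma_C$ permutes the roots with
finitely many orbits, $\hat\Gamma$ is finitely generated. Note that
$\tau_{\hat\nu}$ fixes the wall $P_\nu$ pointwise.

\subsection{Thinness}
\begin{Prop}\label{thin}
Let $\Gamma\subset\SO(V)$ be a subgroup of finite index in $\hat\Gamma$. Then
$\Gamma$ is Zariski dense in $\SO(V)$, and is not a lattice in $\SO(p,q)$.
\end{Prop}

\begin{proof}
Let $\mathfrak g\subset\mathfrak{so}(V)=\bigwedge^2V$ be the Lie algebra of
the Zariski closure of $\hat\Gamma$. By Borel density, $\mathfrak g$ contains
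$\bigwedge^2(X\cap\nu^\perp)$ for each outward normal $\nu$. These are
maximal subalgebras of $\bigwedge^2X$, and there are at least two of them.
So $\mathfrak g\supset\bigwedge^2X$. Let $\nu$ have type $j$, and let
$0\ne v\in X\cap\nu^\perp$. Then $\tau_{\hat\nu}$ takes $v\wedge\nu$ to
$v\wedge(\nu-2A_j\hat\nu)$. Hence $\mathfrak g$ contains $v\wedge u_j$, and
therefore $X\wedge u_j$, for every $j$. These subspaces generate
$\bigwedge^2V$.

For the second assertion we use the usual positivity argument for reflection
groups, compare \cite{V}. Distinct outward normals have inner product at most
$-a$, and hence so do distinct roots. Suppose that a vector $v$ satisfies
\begin{equation}\label{ping}
\ip v\alpha+\ip v\beta\le0\quad\text{for all distinct roots }\alpha,\beta,
\end{equation}
and that $\ip v\alpha=-h\le0$ for a particular root $\alpha$. Then
$v'=\tau_\alpha v=v+(2h/a)\alpha$ has $\ip{v'}\alpha=h$, and
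\[
\ip{v'}\beta\le\ip v\beta-2h\le-h\qquad(\beta\ne\alpha).
\]
So $v'$ satisfies \eqref{ping}, and the step can be repeated with any root
other than $\alpha$.

Every $\gamma\in\hat\Gamma$ has the form
$\tau_{\alpha_k}\cdots\tau_{\alpha_1}\gamma_0$, with $\gamma_0\in\Gamma_C$ and
consecutive roots distinct. Points of $C$ have non-positive inner product
with every root. Thus for $z\in C$ the vector $\gamma z-\gamma_0z$ is a
non-negative combination of roots, and
\[
\ip z{\gamma z}\le\ip z{\gamma_0z}\le-1 .
\]
The closed convex cone spanned by $\Gamma z$ therefore does not contain
$-z$. It is $\Gamma$-invariant, and has non-empty interior by Zariski
density. So it meets the connected homogeneous space $\{Q=-1\}$ of
$\SO(p,q)^\circ$ in a proper closed invariant set of positive measure. By
Moore's theorem \cite{Mo}, a lattice acts ergodically on this space, as the
point stabilizers are non-compact. Hence $\Gamma$ is not a lattice.
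\end{proof}

\subsection{Reduced vectors}
Let $w=x+y$ be non-zero, with $Q(w)\ge0$. Then $x\ne0$, and
\begin{equation}\label{norm}
Q(x)=Q(w)+\sum d_jy_j^2 .
\end{equation}
We call $w$ \emph{reduced} if it is orthogonal to some point of $C$.
Equivalently, $Q(x)>0$ and $P_x$ meets $C$. If $P_x$ crosses a wall $P_\nu$
of $C$, then $w$ and $\tau_{\hat\nu}w$ are both reduced.

\begin{Lem}\label{reduce}
Let $0\ne w\in L$, with $Q(w)\ge0$. Then either $\hat\Gamma w$ contains a
reduced vector, or one of the orbits $\pm\hat\Gamma w$ contains an isotropic
vector $x\in L_X$ with $\ip x\cdot<0$ on $\HH$ and $\ip x\nu\le0$ for all
outward normals $\nu$.
\end{Lem}

\begin{proof}
Each generator takes $C$ to a set meeting $C$, so $\hat\Gamma C$ is
connected. If the orbit contains no reduced vector, then $\ip w\cdot$ does
not vanish on $\hat\Gamma C$. Changing the sign of $w$, we may take it to be
negative there. Fix $z_0\in L_X$ with a positive multiple in the interior of
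$C$. The numbers $\ip{\gamma w}{z_0}$ are negative integers, so we may assume
that $\ip w{z_0}$ is the largest of them. Since $\ip{\hat\nu}{z_0}<0$,
comparison with $\tau_{\hat\nu}w=w-2t\hat\nu$ shows that $t\le0$ for every
$\nu$.

Suppose that $Q(x)>0$. The half-space $\{\ip x\cdot\ge0\}$ misses $C$, so it
lies in $\{\ip\nu\cdot>0\}$ for some $\nu$, of type $j$ say. Hence
$s\ge\sqrt{Q(x)/a}$. By \eqref{norm}, $|y_j|\le\sqrt{Q(x)/d_j}$. Therefore
\[
t\ge\sqrt{Q(x)/a}\,\bigl(A_j-B_j\sqrt{ad_j}\bigr)>0,
\]
a contradiction. Now \eqref{norm} gives $Q(x)=0$ and $y=0$. The inequality
$t\le0$ then reads $\ip x\nu\le0$.
\end{proof}

\section{Proof of Theorem \ref{cusps}: a Euclidean Algorithm}\label{sec:cusps}
\subsection{Choice of the group}
Choose $u_1\in\Z^{p+2}$ with $Q(u_1)=-d<0$, and put $X=u_1^\perp$. By Meyer's
theorem, $X$ contains a vector $e$ whose norm $a$ is any prescribed prime.
Take this prime large, so that $ad$ is not a square.

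If $p=3$, then $\det X$ is negative, and we also require it to be a
non-residue modulo $a$. Then
$X\otimes\Q_a\cong\langle a,-a\rangle\perp U$, where $U$ is an anisotropic
unimodular plane. So $X\cap e^\perp$ is locally $\langle-a\rangle\perp U$,
which is anisotropic.

Complete $e$ to an orthogonal basis of $X$ with integer norms. Apply
Sections \ref{sec:walls} and \ref{sec:bent} with $r=1$, omitting the index
$j$. Since $L$ is commensurable with $\Z^{p+2}$, the group
$\Gamma=\hat\Gamma\cap\SO(Q,\Z)$ has finite index in $\hat\Gamma$. It is
finitely generated, and thin by Proposition~\ref{thin}. It remains to show
that $\hat\Gamma$ has finitely many orbits on rational isotropic lines. We
take the two cases of Lemma~\ref{reduce} in turn.

\subsection{The reduced case}
Let $w=x+yu_1\in L$ be reduced and isotropic. Then $Q(x)=dy^2>0$, and we may
assume that $y>0$. By \eqref{refl}, the reflection $\tau_{\hat e}$ replaces
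$y$ by
\[
y'=y\bigl(\kappa-2AB\sqrt{ad}\;\theta(x)\bigr).
\]
As $\theta\to1$, the factor tends to $(A-B\sqrt{ad})^2$, which lies in
$(0,\frac14)$. So there is an open interval $I\subset(0,1)$ on which
$0<y'<y/2$.

The algorithm is now as follows. If possible, move $w$ by $\Gamma_C$ so that
$\theta(x)\in I$, and apply $\tau_{\hat e}$. The result is reduced, and its
last coordinate is a positive integer less than $y/2$. So the algorithm stops
after at most $\log_2y$ steps. When it stops, Corollary~\ref{angle} lets us
move $x$ by $\Gamma_C$ to a multiple of an element of $F_I$. Each plane
$\Q x\oplus\Q u_1$ contains at most two isotropic lines. Thus this case gives
finitely many orbits.

\subsection{The remaining case}
Let $x$ be as in the second alternative of Lemma~\ref{reduce}. If
$\ip x\nu=0$ for some outward normal $\nu$, then $\Q x$ is a cusp of the
lattice $\Delta_\nu\subset\Gamma_C$ acting on $P_\nu$. There are finitely
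many $\Gamma_C$-orbits of such $\nu$, and each $\Delta_\nu$ has finitely many
orbits of cusps.

Otherwise $\ip x\nu<0$ for all $\nu$. Then $C$ is the only chamber with this
property. Indeed, for $C'\ne C$ there are outward normals $\nu$ of $C$ and
$\nu'$ of $C'$ such that $\{\ip\nu\cdot<0\}$ and $\{\ip{\nu'}\cdot<0\}$ are
disjoint. Hence two such cusps which are $\Delta$-equivalent are
$\Gamma_C$-equivalent. As $\Delta$ has finitely many orbits of cusps, the
theorem follows. \qed

\section{Proof of Theorem \ref{exact}: the Local-Global Principle}\label{sec:exact}
\subsection{Choice of the group}
Put $V=\Q^n$ and $r=q-1\ge2$. Choose a negative definite subspace $Y$ of
dimension $r$, with an orthogonal basis $u_1,\dots,u_r$ of which no member is
orthogonal to $w^0$. Put $X=Y^\perp$ and write $w^0=x^0+y^0$. Then every
$y_j^0$ is non-zero, and $Q(x^0)>0$.

Choose $f\in X$ orthogonal to $x^0$, with $Q(f)<0$. The orthogonal complement
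of $x^0$ and $f$ in $X$ is positive definite of dimension $p-1\ge3$, so it
represents infinitely many square classes. Choose $e$ in it so that none of
$-Q(e)Q(f)$ and $-Q(e)Q(u_j)$ is a square. Complete $x^0,f,e$ to an
orthogonal basis of $X$.

Replace all basis vectors by submultiples, so that they span a lattice
$L\supset\Z^n$. Then multiply $Q$ by a positive integer, so that it is
integral on $L$. We keep the names $e,f,u_j$ for the rescaled basis vectors,
while $x^0\in L_X$ still denotes the component of $w^0$. Now make the
following choices, in order.
\begin{itemize}
\item A positive multiple $c$ of $8\,Q(x^0)^3\det L$, with $cL\subset\Z^n$.
\item A hyperbolic element $b\in\Delta_0$ fixing $\{e,f\}^\perp$ pointwise,
with $b\equiv1\bmod c$ and translation length greater than $2R$. It exists by
Pell's equation. The vectors $e_j=b^{j-1}e$ satisfy \eqref{spacing} and are
orthogonal to $x^0$.
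\item A multiple $N$ of $c$, large enough for Section~\ref{sec:walls} and
larger than all $2|y_j^0|$. We put $S=cN$ and
\[
\Delta=\{\,\delta\in\SO(L_X)\,:\,\delta\equiv1\bmod N,\ \
\delta x^0\equiv x^0\bmod S\,\}.
\]
\item Solutions of $A_j^2-ad_jB_j^2=1$ with $S\mid B_j$. We put
$D_j=2aA_jB_jS$.
\end{itemize}
These determine $\hat\Gamma$. Note that $A_j>S$, and that
\begin{equation}\label{kappa}
\kappa_j\equiv1\bmod S,\qquad\kappa_j\equiv-1\bmod A_j,\qquad
\kappa_j^2=1+4ad_jA_j^2B_j^2\equiv1\bmod D_j .
\end{equation}

For $0\ne x\in L_X$, let $g(x)$ be the largest integer prime to $S$ which
divides $x$.

\begin{Def}
The set $\mathcal O$ consists of the $w=x+y\in L$ with $Q(w)=Q(w^0)$ such that
\begin{itemize}
\item[(a)] $x\equiv x^0\bmod S$;
\item[(b)] for each $j$, either $y_j\equiv y_j^0$ or
$y_j\equiv\kappa_jy_j^0$ modulo $D_j$;
\item[(c)] $\gcd\bigl(g(x),A_1B_1y_1,\dots,A_rB_ry_r\bigr)=1$.
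\end{itemize}
\end{Def}

On $\mathcal O$ we have $y_j\equiv y_j^0\not\equiv0\bmod S$. So every $y_j$ is
non-zero, and $Q(x)>0$.

\begin{Lem}\label{invariant}
The set $\mathcal O$ is $\hat\Gamma$-invariant. On it, a reflection of type $j$
multiplies $y_j$ by $\kappa_j$ modulo $D_j$.
\end{Lem}

\begin{proof}
Invariance under $\Gamma_C$ is clear. Let $\nu=\pm\delta e_j$, with
$\delta\in\Delta$. Then
$\ip x\nu=\pm\ip{\delta^{-1}x-x^0}{e_j}$ lies in $aS\Z$. So $S$ divides both
$s$ and $t$. By \eqref{refl}, $x'\equiv x\bmod S$ and
$y_j'\equiv\kappa_jy_j\bmod D_j$. With \eqref{kappa}, this shows that (a) and
(b) are preserved.

Suppose that a prime $\ell\nmid S$ divides $x$ and all $A_iB_iy_i$. Then it
divides $s$ and $A_jt$, hence also $x'$ and $A_jB_jy_j'$. Thus failure of (c)
is preserved. As $\tau_{\hat\nu}$ is an involution, so is (c).
\end{proof}

\subsection{Orbits of the lattice $\Delta$}
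We use two forms of strong approximation, due to Eichler and Kneser, see
\cite[Chapters 9 and 10]{Ca}. For an indefinite rational form in at least
three variables, the rational points of the spin group are dense in its
finite adelic points. In at least four variables, the same holds for the
quadric $\{Q=\mu\}$, where $\mu\ne0$.

\begin{Lem}\label{arith}
Let $x\in L_X$, with $x\equiv x^0\bmod S$ and $Q(x)>0$.
\begin{itemize}
\item[(i)] If $x'\in L_X$, $x'\equiv x^0\bmod S$, $Q(x')=Q(x)$ and
$g(x')=g(x)$, then $x'\in\Delta x$.
\item[(ii)] Let $\nu\in\pm\Delta e_j$, and let $s$ be a multiple of $Sg(x)$
with $as^2<Q(x)$. Then $\Delta x$ contains a vector $v+s\nu$ with $v\perp\nu$
and $g(v)=g(x)$.
\end{itemize}
\end{Lem}

\begin{proof}
(i) Let $K_\ell$ be the compact open subgroup of $\Spin(X)(\Q_\ell)$ whose
elements preserve $L_X\otimes\Z_\ell$ and satisfy on it the congruences
defining $\Delta$. We first find $k_\ell\in K_\ell$ with $k_\ell x=x'$.

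If $\ell\nmid S$, then $\ell$ is odd and $L_X\otimes\Z_\ell$ is unimodular of
rank at least five. It splits off two hyperbolic planes. So the Eichler
transvections generate a group which is transitive on the primitive vectors
of each norm. Apply this to $x/g(x)$ and $x'/g(x)$.

If $\ell\mid S$, put $v=(x+x')/2$. Then $\tau_v\tau_x$ takes $x$ to $x'$. We
have $v\equiv x\bmod S/2$ and $Q(v)\equiv Q(x)\equiv Q(x^0)\bmod S$. Hence
$Q(v)/Q(x)$ lies in $1+8N\Z_\ell$ and is a square. So $\tau_v\tau_x$ lifts to
the spin group. Moreover,
\[
\tau_v\tau_x-1=(\tau_v-\tau_x)\tau_x\in
S\,Q(x^0)^{-3}\operatorname{End}(L_X\otimes\Z_\ell).
\]
Thus $\tau_v\tau_x\equiv1\bmod N$. It fixes $x^0$ modulo $S$, because it takes
$x$ to $x'$. So its lift lies in $K_\ell$.

By Witt's theorem, some element of $\SO(X)$ takes $x$ to $x'$. The spinor norm
is surjective on $\SO(x^\perp)$, since $x^\perp$ is indefinite of dimension at
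least three. So we may take this element to come from some
$\sigma\in\Spin(X)(\Q)$. The adele $(\sigma^{-1}k_\ell)_\ell$ fixes $x$. Strong
approximation gives $\eta\in\Spin(x^\perp)(\Q)$ with $\sigma\eta\in K_\ell$ for
all $\ell$. The image of $\sigma\eta$ lies in $\Delta$ and takes $x$ to $x'$.

(ii) Applying an element of $\Delta$, and changing the sign of $s$ if needed,
we may assume that $\nu=e_j$. Write $L_X=L'\perp\Z e_j$, so that $x^0\in L'$.
By (i), it suffices to find $v\in L'$ with
\[
Q(v)=Q(x)-as^2,\qquad v\equiv x^0\bmod S,\qquad g(v)=g(x).
\]
The lattice $L'$ is indefinite of rank $p\ge4$, and $Q(x)-as^2\ne0$. By strong
approximation, it is enough to solve these conditions locally.

For $\ell\nmid S$, the lattice $L'\otimes\Z_\ell$ splits off a hyperbolic
plane. So it primitively represents the integer $(Q(x)-as^2)/g(x)^2$. For
$\ell\mid S$, write $x=v_0+s_0e_j$. Here $v_0\equiv x^0\bmod S$ and
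$S\mid s_0$. The number $1+a(s_0^2-s^2)/Q(v_0)$ lies in $1+8S\Z_\ell$, so it
has a square root $\rho\in1+S\Z_\ell$. Take $v=\rho v_0$.
\end{proof}

\subsection{Transitivity}
The next lemma is the basic step of the algorithm. The integer $s$ plays the
part of a partial quotient, and can be chosen freely in a given range.

\begin{Lem}\label{move}
Let $w=x+y\in\mathcal O$ be reduced. Then $P_x$ is not a wall. Let
$1\le j\le r$, and let $s$ be a multiple of $Sg(x)$ with $as^2<Q(x)$. Then
$\hat\Gamma w$ contains a reduced vector $x'+y'$ with
\[
y_j'=\kappa_jy_j-2aA_jB_js,\qquad y_i'=y_i\quad(i\ne j),\qquad g(x')\mid g(x).
\]
If $s=0$, then moreover $g(x')=\gcd(g(x),A_jB_jy_j)$.
\end{Lem}

\begin{proof}
Choose an outward normal $\nu$ of type $j$. Lemma~\ref{arith}(ii) gives
$x_1=v+s\nu\in\Delta x$. Since $as^2<Q(x)$, the hyperplane $P_{x_1}$ crosses
$P_\nu$. So neither $P_{x_1}$ nor $P_x$ is a wall. As $s=0$ is always
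permitted, this proves the first assertion.

By Corollary~\ref{same}, $x_1+y\in\Gamma_Cw$. Take
$x'+y'=\tau_{\hat\nu}(x_1+y)$, which is reduced. By \eqref{refl}, $y'$ is as
stated, and $x'=v+s'\nu$ for an integer $s'$. Since $\Z\nu$ is an orthogonal
summand of $L_X$, we have $g(x')=\gcd(g(v),s')$. If $s=0$, then
$s'=2d_jA_jB_jy_j$, and $2d_j$ divides $S$.
\end{proof}

\begin{Prop}\label{transitive}
The group $\hat\Gamma$ is transitive on $\mathcal O$.
\end{Prop}

\begin{proof}
Since $y\ne0$ on $\mathcal O$, Lemma~\ref{reduce} shows that every orbit in
$\mathcal O$ contains a reduced vector. Apply Lemma~\ref{move} with $s=0$ for
$j=1,\dots,r$ in turn. By (c), we reach a reduced vector with $g(x)=1$. Further
steps preserve these two properties.

Two such vectors with the same $y$ have the same $Q(x)$, by \eqref{norm}. They
are therefore $\Gamma_C$-equivalent, by Lemma~\ref{arith}(i) and
Corollary~\ref{same}. So let $w$ and $w^*$ be two such vectors. It suffices to
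make $y$ and $y^*$ equal by steps of Lemma~\ref{move}.

Consider one index $j$. By (b) and \eqref{kappa}, after at most one step with
$s=0$ we have $\kappa_jy_j\equiv y_j^*\bmod D_j$. Then
\[
s=\frac{\kappa_jy_j-y_j^*}{2aA_jB_j}
\]
is a multiple of $S$, and the step with this $s$ replaces $y_j$ by $y_j^*$. By
\eqref{norm}, the step is permitted as soon as some other coordinate $y_i$ is
large enough in terms of $y_j$ and $y_j^*$.

Now use steps with $s=0$ to multiply $y_1$ by a high power of $\kappa_1$. Then
make $y_j=y_j^*$ for all $j\ge2$. Next multiply both $y_2$ and $y_2^*$ by the
same high power of $\kappa_2$. Finally, make $y_1=y_1^*$.
\end{proof}

\subsection{Return to $\Z^n$}
Let $\Gamma=\hat\Gamma\cap\SO(V)$. It consists of the words containing an even
number of reflections. On $L$, the elements of $\Gamma_C$ are $\equiv1\bmod c$.
Every $\tau_{\hat\nu}$ is $\equiv\tau_e\bmod c$, because $b$ and $\Delta$ are
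trivial modulo $c$, while $B_j\equiv0$ and $A_j^2\equiv1$. So $\Gamma$ is
trivial modulo $c$. As $cL\subset\Z^n\subset L$, it lies in $\SO(Q,\Z)$. It is
finitely generated, and thin by Proposition~\ref{thin}.

Put $M=D_1\cdots D_r$. Let $w\in\Z^n$ be primitive, with $Q(w)=Q(w^0)$ and
$w\equiv w^0\bmod M$. Then $w$ satisfies (a) and (b). Suppose that a prime
$\ell\nmid S$ divides $x$ and all $A_jB_jy_j$. It does not divide $M$, since
otherwise it would divide $x^0$ and hence $c$. So it divides $w$ in $L$, which
contradicts primitivity. Thus $w\in\mathcal O$, and in particular
$w^0\in\mathcal O$.

By Proposition~\ref{transitive}, $w=\gamma w^0$ for some
$\gamma\in\hat\Gamma$. By Lemma~\ref{invariant} and \eqref{kappa}, each
reflection of type $j$ changes the sign of $y_j$ modulo $A_j$. The other
generators fix $y_j$. Now $y_j\equiv y_j^0\bmod A_j$, and $0<2|y_j^0|<A_j$. So
a word for $\gamma$ contains an even number of reflections of each type, and
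$\gamma\in\Gamma$.

Thus $\Gamma w^0$ contains all primitive solutions congruent to $w^0$ modulo
$M$. Translating by $\Gamma$ gives the theorem. \qed

\section{Proof of Theorem \ref{linear}: Primitive Vectors}\label{sec:linear}
Take $L_X=\Z^n$, with $Q=x_1^2+\dots+x_{n-1}^2-3x_n^2$, and let $e$ be the
first basis vector. For $n=4$ the space $e^\perp$ is anisotropic, so
Section~\ref{sec:walls} applies with $r=1$. Put
\[
h=\operatorname{diag}(-2,1,\dots,1),\qquad
\Gamma=\langle\,\Gamma_C,\ h\Gamma_Ch^{-1}\rangle .
\]
Since $N$ is even, $\Gamma$ is a finitely generated subgroup of $\SL_n(\Z)$.

\subsection{Thinness}
As in Proposition~\ref{thin}, the Lie algebra of the Zariski closure of
$\Gamma$ contains $\mathfrak{so}(Q)$. It also contains the different
subalgebra $h\,\mathfrak{so}(Q)h^{-1}$. As $\mathfrak{so}(Q)$ is maximal in
$\mathfrak{sl}_n$, the group $\Gamma$ is Zariski dense.

Let $\mathcal L\subset e^\perp$ be the closed convex cone spanned by $P_e$, and
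put $\Pi^\pm=\mathcal L\pm\R_{\ge0}\,e$. Then $C\subset\Pi^-$ and
$h^{\pm1}\Pi^-=\Pi^+$. Let $\gamma\in\Gamma_C$, with $\gamma e\ne e$. Since
$\gamma P_e\subset C$, we have $\gamma\mathcal L\subset\Pi^-$. Write
$\gamma e=v+\ip{\gamma e}e\,e$. Here $\ip{\gamma e}e\le-1$, so $Q(v)\le0$. Also
$\ip v\cdot=\ip{\gamma e}\cdot<0$ on $P_e$, so $v\in\mathcal L$. Hence
$\gamma\Pi^+\subset\Pi^-$.

Elements of $\Gamma_C$ fixing $e$ commute with $h$. So each element of $\Gamma$
can be written as $\gamma_0h\gamma_1h^{-1}\cdots h^{-1}\gamma_{2k}$, with
$\gamma_i\in\Gamma_C$ and $\gamma_ie\ne e$ for $0<i<2k$. It follows that
$\Gamma C\subset\Pi^+\cup\Pi^-$, which lies in a half-space. A subgroup of
finite index in $\SL_n(\Z)$ contains powers of all elementary matrices, and so
has no non-zero orbit in a half-space. Thus $\Gamma$ is thin.

\subsection{Descent}
Consider the linear forms $w\mapsto\ip{\gamma w}z$, with $z\in C$ and
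$\gamma\in\Gamma\cup h^{-1}\Gamma$. The forms with $\gamma=1$ make up a
connected $\Gamma_C$-invariant set. Those with $\gamma=h^{-1}$ make up a
connected $h\Gamma_Ch^{-1}$-invariant set. The two sets share the forms with
$z\in P_e$. Hence the whole family is connected.

Let $\Omega$ be the set on which all these forms are non-positive. It is a
closed convex $\Gamma$-invariant cone, and it contains no line because $C$
spans $\R^n$.

Let $w\in\Z^n$ lie outside $\Omega\cup-\Omega$. Then some form of the family
vanishes at $w$. So there is an $x$ in $\Gamma w$ or in $h^{-1}\Gamma w$ such
that $Q(x)>0$ and $P_x$ meets $C$. Give $x$ the height $Q(x)$ in the first case
and $2Q(x)$ in the second. Heights are positive elements of $\frac12\Z$, so we
may choose $x$ of least height.

Applying $\Gamma_C$ changes neither the case nor the height. If
$|\theta(x)|<1$, then the hyperplanes of $h^{\pm1}x$ still meet $C$. In the
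first case, passing to $h^{-1}x$ multiplies the height by
$2-\frac32\theta^2$, which is less than $1$ on $I=(\frac9{10},1)$. In the
second case, passing to $hx$ multiplies it by $\frac12(1+3\theta^2)$, which is
less than $1$ on $I'=(0,\frac12)$. By minimality and Corollary~\ref{angle},
some $\Gamma_C$-translate of $x$ is a multiple of an element of
$F_I\cup F_{I'}$. Hence $\Gamma w$ meets one of finitely many lines, and each
line contains at most two primitive vectors.

It remains to make $\Omega$ narrow. Some primitive integral linear form
$\phi$ is positive on $\Omega\setminus\{0\}$. Choose $0\ne v\in\Z^n$ with
$\phi(v)=0$. As $k\to\infty$, the transvections $w\mapsto w+k\phi(w)v$ move
the directions of $\Omega$ uniformly toward that of $v$. Conjugating $\Gamma$
by one of them completes the proof. \qed

\end{document}
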